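\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

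\begin{document}

\title[Irrational homogeneous varieties]
{Irrational homogeneous varieties with simply connected stabilizer}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Over an algebraically closed field of characteristic~$0$, we construct
homogeneous varieties $G/H$ which are not retract rational, hence not
stably rational, although $G$ and $H$ are both semisimple and simply
connected. The stabilizer $H$ can be a power of $G_2$, of $F_4$, of
$\Spin_{10}$, or of $\Spin_N$ for any $N\geqslant 7$ with
$N\equiv 0,\pm1 \pmod 8$. In the opposite direction, we prove in every
characteristic that $G/H$ is rational whenever $H$ is special. It follows
that in characteristic~$0$, a simply connected group $S$ whose simple
factors have rank $\leqslant 4$ is special if and only if all homogeneous
varieties $G/S^m$ are rational.
\end{abstract}

\maketitle

\tableofcontents

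\section{Introduction}

We fix an algebraically closed field $k$. A variety which is homogeneous
under a connected linear algebraic group $G$ over $k$ is dominated by the
rational variety $G$, so it is unirational. Saltman's examples \cite{Sa}
show that it need not be rational when the stabilizer is finite. The case
of a connected stabilizer is the subject of the paper \cite{CZ} of Chin and
Zhang.

\begin{problem}
\label{RatPbm}
Is $G/H$ rational for every connected closed subgroup $H$ of a connected
linear algebraic group $G$?
\end{problem}

Chin and Zhang give an affirmative answer when $H$ is solvable, when $H$ has
maximal rank in a group of certain types, and in characteristic~$0$ when
$\dim(G/H)\leqslant 10$. They also show that a counter-example of least
dimension would have $G$ and $H$ semisimple.

Among semisimple stabilizers, the simply connected ones look least likely to
give a counter-example. Torsors under such a group carry no Brauer classes,
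and the centralizers of its semisimple elements are connected. If $G$ is
simply connected too and $k=\mathbb{C}$, then $G/H$ is a $2$-connected affine
variety. We show that the answer to problem~\ref{RatPbm} is negative even in
this case, and already for powers of $G_2$. We also show that it is
affirmative for all simply connected stabilizers of types $A$ and $C$.

\begin{setup}
\quad
The main results are theorems~\ref{ThA} and~\ref{ThB}, and they combine to
give cor.~\ref{dichotomy}.

Theorem~\ref{ThA} says that $G/H$ is rational, in any characteristic,
whenever $H$ is special in the sense of Serre. Stable rationality is
immediate here, and the point is to remove the word ``stable''. This
contains the connected case of \cite[Th.~2.9]{CZ} and the types $A$ and $C$
of \cite[Th.~3.1]{CZ}.

Theorem~\ref{ThB} is the principal result. Let $k$ have characteristic~$0$,
and let $S$ be a simply connected semisimple group having a factor
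\[
  G_2,\qquad F_4,\qquad \Spin_{10},\qquad\text{or}\qquad
  \Spin_N \quad (N\geqslant 7,\ N\equiv 0,\pm 1 \bmod 8).
\]
Then some power $H=S^m$ embeds in a product $G$ of spin groups in such a way
that $G/H$ is not retract rational. The obstruction is an anisotropic Pfister
form over $k(G/H)$ which is everywhere unramified.

Here is the construction for $S=G_2$. An $S$-torsor amounts to a $3$-fold
Pfister form. We index the factors of $H$ by the $3$-dimensional subspaces
$\ell$ of a large $\bF_2$-vector space $V$, so that a point of $G/H$ over a
field $K$ gives a family of Pfister forms $\pi_\ell$. The choice of $G$ allows
us to impose polynomial relations on their Witt classes. We impose the
relations which would hold if the $\pi_\ell$ came from a homomorphism
$V\to K^\times/K^{\times2}$. We also impose relations of a single high degree
$n$, which make many products of the $\pi_\ell$ equal to one $n$-fold Pfister
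form $\pi$. Then $\pi$ is unramified at a valuation as soon as enough of the
$\pi_\ell$ are.

The difficulty is that the relations do not provide such a homomorphism, so a
valuation might ramify all the $\pi_\ell$ at once. Prop.~\ref{key} shows that
$\pi$ then becomes hyperbolic over the completion. To prove it, we view the
residue map as a derivation, and show that the coefficients of this derivation
satisfy polynomial equations with no common solution.
\end{setup}

\begin{remark}
\label{earlier}
The obstruction used by Saltman is not available for problem~\ref{RatPbm}: in
characteristic~$0$ the unramified Brauer group of $G/H$ vanishes for connected
$H$, by Bogomolov \cite{Bog} for simply connected $G$, and in general by the
theorem reproved in \cite{Bor}. For simply connected $H$, the degree~$3$
unramified cohomology of $\SL_N/H$ vanishes as well, by Merkurjev \cite{Me}
and Garibaldi \cite{Ga06}. To our knowledge, no irrational homogeneous variety
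with simply connected stabilizer was known.

Two ideas are borrowed from elsewhere. Producing an unramified class of degree
$n$ by splitting other classes of degree $n$ generically is due to
Colliot-Th\'el\`ene and Ojanguren \cite{CTO}, and its formulation in terms of
exterior algebra is due to Peyre \cite{Pe}. Lemma~\ref{lcm} on common factors
of Pfister forms is known. It is the well-definedness of an invariant studied
by Chapman and Levin \cite{CL}, which extends Rost's invariant of degree~$5$ of
$\Spin_{12}$ (cf.~\cite[\S20]{Ga09}); see also Wadsworth and Shapiro \cite{WS}.
\end{remark}

\begin{setup}
\quad
Algebraic groups and their closed subgroups are smooth unless we speak of
subgroup schemes. Torsors are taken over fields containing $k$. The quotient
of a variety by a group is understood birationally, as a model of the field of
invariants. A variety $X$ is \emph{retract rational} if the identity map of
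some dense open subset of $X$ factors through an open subset of an affine
space. Stably rational varieties are retract rational (cf.~\cite[\S1]{CTS}).
\end{setup}

\section{Quotients by special subgroups}

The characteristic of $k$ is arbitrary in this section. We consider connected
linear algebraic groups $H$ such that the derived group of the reductive
quotient $H/R_u(H)$ is a product of groups $\SL_n$ and $\Sp_{2n}$. All their
torsors over fields are trivial, and by the classification of Serre and
Grothendieck (cf.~\cite{Gr}) they are exactly the \emph{special} groups. Two
lemmas prepare for theorem~\ref{ThA}.

\begin{lemma}[Rosenlicht]
\label{Ros}
Let $C$ be a connected solvable linear algebraic group over $k$.
\begin{itemize}
\item[(a)]
If $C$ acts on an irreducible variety $X$, then $k(X)$ is purely
transcendental over $k(X)^C$.
\item[(b)]
If $K\supseteq k$ is a field and $D\subseteq C_K$ is a closed subgroup scheme,
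then $D\backslash C_K$ is rational over $K$.
\end{itemize}
\end{lemma}

See \cite[Th.~10]{Ro56} and \cite[Lemma~2.6]{CZ} for (a), and
\cite[Th.~5]{Ro63} for (b).

\begin{lemma}
\label{trig}
Let $H$ be special, let $B_H$ be a Borel subgroup of $H$, and let
$K\supseteq k$ be a field. Let $D\subseteq H_K$ be a closed subgroup scheme
which is isomorphic to a group scheme of upper triangular matrices over $K$.
Then $D$ is conjugate under $H(K)$ to a subgroup scheme of $(B_H)_K$.
\end{lemma}

\begin{proof}
The standard module of each simple factor of the derived group of $H/R_u(H)$
extends to $H/R_u(H)$, because its highest weight extends to a character of a
maximal torus. In the symplectic case the extension acts by similitudes. The
variety $H/B_H$ is the product of the varieties of complete flags in these
modules, the flags being isotropic in the symplectic case.

Every non-zero representation of $D$ over $K$ has a stable line
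(cf.~\cite[Th.~16.2]{Mi}). We pass to the quotient by such a line $L$, or to
$L^\perp/L$ in the symplectic case, and repeat. This gives a $K$-point of
$H/B_H$ fixed by $D$. As $H(K)$ is transitive on $(H/B_H)(K)$, the lemma
follows.
\end{proof}

\begin{theorem}
\label{ThA}
Let $H$ be a special closed subgroup of a connected linear algebraic group
$G$. Then the variety $G/H$ is rational.
\end{theorem}

\begin{proof}
Let $U_H$ be the unipotent radical of a Borel subgroup of $H$, and let $B_H^-$
be a Borel subgroup of $H$ such that $B_H^-U_H$ is open in $H$. Let $B$ be a
Borel subgroup of $G$ containing $U_H$, with unipotent radical $U$. Put
\[
  Y:=B\backslash G,\qquad Z:=B\backslash G/H,\qquad K:=k(Z).
\]
The open $U$-orbit in $Y$ is $R_u(G)\backslash U$. So $Y/U_H$ is birational to
$U/R_u(G)U_H$, which is rational by lemma~\ref{Ros}(b); this observation is
\cite[Lemma~5.2(a)]{CZ}. By lemma~\ref{Ros}(a), $G/H$ is birational to
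$Z\times\bP^e$ for some $e$. It therefore suffices to show that $Y/U_H$ is
birational to $Z\times\bP^{e'}$ with $e'\leqslant e$.

Since $H$ is special, $G$ is birational to $(G/H)\times H$ over $G/H$. Thus
$k(G)$ is purely transcendental over $K$. By \cite[Th.~2]{Ro56}, after
shrinking $Z$ there is a dense open $(B\times H)$-stable subset of $G$ with
geometric quotient $Z$. Its generic fiber is rational over $K$, so it has a
$K$-point $g$, and it is the orbit $B_K\,g\,H_K$. Let
$D:=H_K\cap g^{-1}B_K\,g$ be the scheme-theoretic intersection. Counting
dimensions gives
\[
  e=\dim B-\dim D,
\]
and we have $k(Y)=K(D\backslash H_K)$.

By lemma~\ref{trig}, we may multiply $g$ on the right by an element of $H(K)$
and assume that $D\subseteq (B_H^-)_K$. The open $B_H^-$-orbit in $H/U_H$ is
the solvable group $C:=B_H^-/R_u(H)$. If $\overline D$ denotes the image of
$D$ in $C_K$, we obtain
\[
  k(Y)^{U_H}=K(H/U_H)^{D}=K(\overline D\backslash C_K).
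\]
By lemma~\ref{Ros}(b) this field is purely transcendental over $K$. Its
transcendence degree $e'$ is at most $\dim B_H^--\dim D$, and this is at most
$\dim B-\dim D=e$.
\end{proof}

\section{Families of Pfister forms}
\label{families}

For the rest of the paper $k$ has characteristic~$0$, and all fields over
which we take quadratic forms contain $k$. The aim of this section is
prop.~\ref{key}. Our reference for quadratic forms is \cite{Lam}.

\begin{setup}
\label{notW}
\quad
As $-1$ is a square in $K$, the Witt ring $W(K)$ is an $\bF_2$-algebra, and
the square of a Witt class is its dimension modulo~$2$. So the units of $W(K)$
are the classes $\varepsilon$ of odd dimension, and they satisfy
$\varepsilon^2=1$. We write $I(K)$ for the fundamental ideal and
$\pf{a_1,\dots,a_n}$ for the Pfister form
$\qf{1,a_1}\otimes\dots\otimes\qf{1,a_n}$.

We recall the theorem of Arason and Pfister (cf.~\cite[X.5]{Lam}). A non-zero
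anisotropic form in $I^n(K)$ has dimension $\geqslant 2^n$, and in case of
equality it is similar to a Pfister form. In particular, $n$-fold Pfister forms
which are congruent modulo $I^{n+1}(K)$ are isometric.

For $n\geqslant1$, set
\[
  \cP_n(K):=\{\,\varepsilon\pi \mid \varepsilon\in W(K)^\times,\
  \pi\text{ an $n$-fold Pfister form}\,\}\subseteq W(K).
\]
An element $x=\varepsilon\pi$ is congruent to $\pi$ modulo $I^{n+1}(K)$, so it
determines $\pi$. We write $|x|:=\pi$. This is compatible with products and
field extensions, and $|x|=0$ if and only if $x=0$.
\end{setup}

We include the short proof of the next lemma; see remark~\ref{earlier} for
its origin.

\begin{lemma}
\label{lcm}
Let $\alpha,\beta\in\cP_r(K)$ and
$\omega_1,\omega_2,\eta_1,\eta_2\in\cP_s(K)$. If $\alpha\eta_i=\beta\omega_i$
for $i=1,2$, then $\alpha\eta_1\eta_2=\varepsilon\,\beta\omega_1\omega_2$ for
some unit $\varepsilon$ of $W(K)$.
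\end{lemma}

\begin{proof}
Applying $|\cdot|$, we may assume that all six classes are Pfister forms, and
we prove the equality with $\varepsilon=1$. Put
$\pi:=\alpha\eta_2=\beta\omega_2$. If $\pi$ is hyperbolic, both sides vanish,
so let $\pi$ be anisotropic.

We claim that $\pi=\alpha\rho=\beta\rho$ for some $s$-fold Pfister form
$\rho$. Suppose we have a $j$-fold Pfister form $\rho$, with $j<s$, such that
$\alpha\rho$ and $\beta\rho$ are both Pfister factors of $\pi$; for $j=0$ take
$\rho=\qf1$. Write
$\pi\cong\alpha\rho\perp\varphi\cong\beta\rho\perp\varphi'$. The form
$\varphi\perp\varphi'$ is Witt equivalent to the isotropic form
$\alpha\rho\perp\beta\rho$, and its dimension is at least as large. Hence it
is isotropic, so $\varphi$ and $\varphi'$ represent a common
$c\in K^\times$. By \cite[X.1.10]{Lam}, $\alpha\rho\pf c$ and $\beta\rho\pf c$
are Pfister factors of $\pi$. The claim follows by induction, and then
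\[
  \alpha\eta_1\eta_2=\eta_1\pi=\alpha\eta_1\rho
  =\beta\omega_1\rho=\omega_1\pi=\beta\omega_1\omega_2 .\qedhere
\]
\end{proof}

Let $K=\kappa(\!(t)\!)$. Springer's theorem (cf.~\cite[VI.1]{Lam}) gives
$W(K)=W(\kappa)\oplus\qf tW(\kappa)$. We regard the second residue
$\partial(x_0+\qf tx_1):=x_1$ as a map from $W(K)$ to itself. Since $2=0$ in
$W(K)$, it is a derivation:
\[
  \partial(xy)=x\,\partial y+y\,\partial x .
\]
We call $x\in\cP_n(K)$ \emph{unramified} if $|x|\in W(\kappa)$, and
\emph{ramified} otherwise.

\begin{lemma}
\label{residue}
Let $K=\kappa(\!(t)\!)$ and $n\geqslant2$. If $x\in\cP_n(K)$ is ramified, then
$\partial x\in\cP_{n-1}(K)$, and $x$ is a multiple of $\partial x$ in $W(K)$.
\end{lemma}

\begin{proof}
Using $\pf{at,bt}\cong\pf{at,ab}$, we can write $|x|=\pf{ct}\pi_0$ with
$c\in\kappa^\times$ and $\pi_0$ an $(n-1)$-fold Pfister form over $\kappa$.
Then $\qf t|x|=\qf c|x|$, so $x=\varepsilon|x|$ with $\varepsilon$ a unit of
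$W(\kappa)$. Therefore $\partial x=\qf c\,\varepsilon\pi_0$ and
$x=\qf c\pf{ct}\,\partial x$.
\end{proof}

\begin{setup}
\label{notV}
\quad
Fix an integer $d\geqslant2$. Let $V$ be a finite dimensional $\bF_2$-vector
space, written multiplicatively. Let $R:=\bF_2[V]$ be its group algebra, with
augmentation ideal $J$. For a subspace $\ell$ with basis $a_1,\dots,a_j$, put
\[
  [\ell]:=\sum_{a\in\ell}a=(1+a_1)\cdots(1+a_j).
\]
For dependent $a_i$ the product on the right is zero. A \emph{$d$-plane} is a
subspace of dimension $d$. The ideal $J^d$ is spanned additively by the
elements $[\ell]$ with $\ell$ a $d$-plane, and $J^n/J^{n+1}=\bigwedge^nV$.

A \emph{Pfister homomorphism} over $K$ is an additive and multiplicative map
\[
  \psi: J^d\longrightarrow W(K)
\]
such that $\psi([\ell])\in\cP_d(K)$ for every $d$-plane $\ell$. We do not
assume that $\psi$ extends to $R$.

Let $\Sym(V)$ be the symmetric algebra of $V$ over $\bF_2$. We write $v_a$ for
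its element of degree one attached to $a\in V$, so that $v_{ab}=v_a+v_b$. Put
$P:=R\otimes\Sym(V)$. This is a polynomial ring over $R$, and $P_s$ denotes
the submodule of polynomials of degree $\leqslant s$. The additive map
\[
  \nabla: R\longrightarrow P_1,\qquad \nabla a:=a\,v_a\quad(a\in V),
\]
is a derivation.
\end{setup}

If $\psi$ came from a homomorphism $V\to K^\times/K^{\times2}$, then
$\qf t\,\partial\psi$ would be obtained from $\nabla$ by substituting for
$v_a$ the valuation of $a$ modulo~$2$. The next lemma is a substitute for this
in general. It gives a meaning to polynomials in the $v_a$ after they are
multiplied by sufficiently many elements of $J^d$.

\begin{lemma}
\label{maps L}
Let $\psi$ be a Pfister homomorphism over $K=\kappa(\!(t)\!)$, and put
$\delta:=\partial\circ\psi$. Let each of $z_1,\dots,z_r$ be a product of three
elements of $J^d$. There are additive maps $L_s:P_s\to W(K)$, for
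$1\leqslant s\leqslant r$, such that:
\begin{itemize}
\item[(a)]
$L_s(g)=\psi(gz_1\cdots z_s)$ for $g\in R$;
\item[(b)]
$\psi(x)L_s(\Phi)=L_s(x\Phi)$ for $x\in J^d$ and $\Phi\in P_s$;
\item[(c)]
$\delta(x)L_s(\Phi)=L_s(\Phi\,\nabla x)$ for $x\in J^d$ and $\Phi\in P_{s-1}$;
\item[(d)]
if $s'\geqslant1$, $s+s'\leqslant r$ and $\Psi\in P_{s'}$, there is
$\gamma\in W(K)$ such that $L_{s+s'}(\Phi\Psi)=\gamma\,L_s(\Phi)$ for all
$\Phi\in P_s$.
\end{itemize}
\end{lemma}

\begin{proof}
For $a\in V$ and $x,y,z\in J^d$, set
\[
  D_a(x,y):=\delta(ax)\psi(ay)+\delta(x)\psi(y),
  \qquad
  \tau_a(x,y,z):=D_a(x,y)\psi(z).
\]
The Leibniz rule and $a^2=1$ give
\[
  D_a(x,y)+D_a(y,x)=\delta(ax\cdot ay)+\delta(xy)=0 .
\]
Also, $\tau_a(x,y,z)$ depends on $y$ and $z$ only through $yz$. Hence $\tau_a$
is symmetric in its three arguments, and a factor from $R$ may be moved from
any argument to any other. It follows that $\tau_a$ is additive in $a$:
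\[
  \tau_{ab}(x,y,z)=\tau_a(bx,by,z)+\tau_b(x,y,z)=\tau_a(x,y,z)+\tau_b(x,y,z).
\]
Two applications of the symmetry also give
\begin{equation}
\label{exchange}
  D_a(x,y)\,\psi(x'y')=\psi(xy)\,D_a(x',y')
  \qquad(x,y,x',y'\in J^d).
\end{equation}

Write $z_i=x_ix_i'x_i''$ with factors in $J^d$. Define an additive map
$\Lambda_i:P_1\to W(K)$ by
\[
  \Lambda_i(g):=\psi(x_ix_i')\,\psi(gx_i''),
  \qquad
  \Lambda_i(gv_a):=D_a(x_i,x_i')\,\psi(gx_i'')
  \qquad(g\in R).
\]
This is well defined because $\tau_a$ is additive in $a$.

We claim that for $i\neq j$ the pairing
$(\Phi,\Psi)\mapsto\Lambda_i(\Phi)\Lambda_j(\Psi)$ on $P_1$ is $R$-balanced and
symmetric. Indeed,
\[
  \Lambda_i(gv_a)\Lambda_j(g'v_b)
  =D_a(x_i,x_i')\,D_b(x_j,x_j')\,\psi(gg'x_i''\cdot x_j'')
\]
depends on $g,g'$ only through $gg'$. By \eqref{exchange} we can move $D_a$ to
the third pair $(gg'x_i'',x_j'')$, then $D_b$ to the first pair, and then $D_a$
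to the second pair. This interchanges $a$ and $b$. If $v_a$ or $v_b$ is
replaced by $1$, at most one such move is needed. The claim follows.

So the product $\Lambda_1(\Phi_1)\cdots\Lambda_s(\Phi_s)$ defines an additive
map on the $s$-th symmetric power of the free $R$-module $P_1$. Multiplication
identifies that power with $P_s$, and we obtain $L_s$ with
\[
  L_s(\Phi_1\cdots\Phi_s)=\Lambda_1(\Phi_1)\cdots\Lambda_s(\Phi_s)
  \qquad(\Phi_i\in P_1).
\]
Properties (a) and (b) are clear. In (d), take for $\gamma$ the value at $\Psi$
of the map built in the same way from $\Lambda_{s+1},\dots,\Lambda_{s+s'}$. For
(c) it suffices to show that $\Lambda_s(\nabla x)=\delta(x)\Lambda_s(1)$. For
$a\in V$ we have
\[
  \Lambda_s(av_a)=\delta(ax_s)\psi(x_s'x_s'')+\delta(x_s)\psi(ax_s'x_s'').
\]
Summing over the elements $a$ which occur in $x$, we get
\[
  \Lambda_s(\nabla x)
  =\bigl(\delta(xx_s)+\delta(x_s)\psi(x)\bigr)\psi(x_s'x_s'')
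  =\delta(x)\psi(z_s). \qedhere
\]
\end{proof}

\begin{proposition}
\label{key}
There is an integer $r$, depending only on $d$, with the following property.
Let $\psi$ be a Pfister homomorphism over $K=\kappa(\!(t)\!)$. Let $A$ and $C$
be subspaces of $V$ with
\[
  \dim A=4d^2-3d+1,\qquad \dim C\geqslant 3dr+d .
\]
If $\psi([\ell])$ is ramified for every $d$-plane $\ell\subseteq A$, then
$\psi([A][C])=0$.
\end{proposition}

\begin{proof}
Write $A=A'\times A''$, with $\dim A'=d^2+1$ and $\dim A''=3d(d-1)$. For a
$d$-tuple $c=(c_1,\dots,c_d)$ of elements of $A'$, put
\[
  y_c:=(1+c_1)\cdots(1+c_d),\qquad \lambda_c:=v_{c_1}\cdots v_{c_d}.
\]
For independent $d$-planes $\ell_1,\dots,\ell_d$ in $A'$, put
\[
  f_{\ell_1,\dots,\ell_d}
  :=\prod_{c\in\ell_1\times\dots\times\ell_d}(1+\lambda_c^2).
\]
Its degree is at most $h:=2d\cdot2^{d^2}$.

\smallskip\noindent
\emph{Step 1: the choice of $r$.}
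We claim that the polynomials $\lambda_c(1+\lambda_c^2)$, for independent
$c_1,\dots,c_d$, and the polynomials $f_{\ell_1,\dots,\ell_d}$ together
generate the unit ideal of $\Sym(A')$.

A common zero is a homomorphism $v$ from $A'$ to the additive group of
$\overline{\bF}_2$, and $v(c_1)\cdots v(c_d)\in\{0,1\}$ for all independent
$c_1,\dots,c_d$. Suppose $v\neq0$. The elements outside $\ker v$ generate $A'$,
so we can choose independent $c_2,\dots,c_d$ among them. Let $\zeta$ be the
inverse of $v(c_2)\cdots v(c_d)$. Then $v(c_1)\in\{0,\zeta\}$ for all $c_1$
outside the span of $c_2,\dots,c_d$. These $c_1$ generate $A'$, so
$v(A')=\{0,\zeta\}$. In every case, therefore, $\dim\ker v\geqslant d^2$.
Taking $\ell_1,\dots,\ell_d$ inside $\ker v$, we find
$f_{\ell_1,\dots,\ell_d}(v)=1$. So there is no common zero, and the
Nullstellensatz proves the claim.

Fix an expression of $1$ as a combination of these polynomials. Let
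$h'\geqslant1$ bound the degrees of its coefficients, and set $r:=3d+h+h'$.
This number depends only on $d$.

Now write $[C]=z_0z_1\cdots z_r$, where $z_0\in J^d$ and each of
$z_1,\dots,z_r$ is a product of three elements $[\ell]$ with $\ell$ a
$d$-plane. Let $L_s$ be the maps which lemma~\ref{maps L} attaches to
$z_1,\dots,z_r$; the labels (a)--(d) below refer to that lemma. Put
$w:=[A'']$.

\smallskip\noindent
\emph{Step 2: for every $d$-tuple $c$ in $A'$,}
\begin{equation}
\label{first}
  L_{3d}\bigl(w\,y_c\,\lambda_c(1+\lambda_c^2)\bigr)=0 .
\end{equation}
We may assume that the $c_j$ are independent, since otherwise $y_c=0$.
Decompose $A''$ into $3d$ subspaces $B_{ij}$ of dimension $d-1$, where
$0\leqslant i\leqslant2$ and $1\leqslant j\leqslant d$. Set
\[
  w_i:=\prod_{j=1}^d[B_{ij}],\qquad
  \omega_i:=\psi(w_i),\qquad
  \eta_i:=\prod_{j=1}^d\delta\bigl((1+c_j)[B_{ij}]\bigr).
\]
Thus $w=w_0w_1w_2$. The subspace $\prod_jB_{ij}$ is a direct product of $d-1$
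$d$-planes, so $\omega_i\in\cP_{d(d-1)}(K)$. The element $c_j$ and the subspace
$B_{ij}$ span a $d$-plane of $A$, so our hypothesis and lemma~\ref{residue}
give $\eta_i\in\cP_{d(d-1)}(K)$.

From $y_cc_j=y_c$ we get
$y_c\nabla\bigl((1+c_j)[B_{ij}]\bigr)=y_c\,v_{c_j}[B_{ij}]$. Applying (c) $d$
times, we find
\begin{equation}
\label{eta}
  \eta_i\,L_{2d}(y_c\Phi)=L_{2d}(y_c\lambda_cw_i\Phi)
  \qquad\text{for }\Phi\in P_d .
\end{equation}
By (a), $\rho:=L_{2d}(y_c)$ lies in $\cP_{d+6d^2}(K)$. Put
$\alpha:=\rho\omega_0$ and $\beta:=\rho\eta_0$. By (b) and \eqref{eta},
\[
  \alpha\eta_i=L_{2d}(y_c\lambda_cw_0w_i)=\beta\omega_i\qquad(i=1,2).
\]
Lemma~\ref{lcm} now yields a unit $\varepsilon$ such that
\[
  L_{2d}(wy_c\lambda_c^2)=\alpha\eta_1\eta_2
  =\varepsilon\,\beta\omega_1\omega_2=\varepsilon\,L_{2d}(wy_c\lambda_c).
\]
We apply (d) with $s'=d$, once for $\Psi=\lambda_c$ and once for $\Psi=1$, and
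obtain
\[
  L_{3d}(wy_c\lambda_c^3)=\varepsilon\,L_{3d}(wy_c\lambda_c^2)
  =\varepsilon^2L_{3d}(wy_c\lambda_c).
\]
Since $\varepsilon^2=1$, this is \eqref{first}.

\smallskip\noindent
\emph{Step 3: for $f=f_{\ell_1,\dots,\ell_d}$,}
\begin{equation}
\label{second}
  L_{3d+h}\bigl(w\,[\ell_1]\cdots[\ell_d]\,f\bigr)=0 .
\end{equation}
Since $d\geqslant2$, we have $\sum_{a\in\ell}v_a=0$ for any $d$-plane $\ell$.
Hence $\nabla[\ell]=\sum_{a\in\ell}(1+a)v_a$, and (c) gives
\[
  \delta([\ell_1])\cdots\delta([\ell_d])\,L_{3d+h}(wf)
  =\sum_{c\in\ell_1\times\dots\times\ell_d}L_{3d+h}(w\,y_c\lambda_cf).
\]
Each term on the right vanishes by \eqref{first} and (d), because
$1+\lambda_c^2$ divides $f$. By lemma~\ref{residue}, $\psi([\ell_j])$ is a
multiple of $\delta([\ell_j])$. So the left side still vanishes when $\delta$
is replaced by $\psi$, and (b) gives \eqref{second}.

\smallskip\noindent
\emph{Step 4: conclusion.}
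In $R$, the element $[A']$ is divisible by each non-zero $y_c$ and by each
product $[\ell_1]\cdots[\ell_d]$. Multiply the expression of $1$ fixed in
step~1 by $[A]=w[A']$. This writes $[A]$ as a combination of the elements
appearing in \eqref{first} and \eqref{second}, with coefficients in $P_{h'}$.
By (d), $L_r([A])=0$. By (a), $\psi([A][C])=\psi(z_0)L_r([A])=0$.
\end{proof}

\section{Families of Pfister forms, continued}
\label{families ctd}

We keep the notation of~\ref{notV}. We now choose $V$, together with relations
in a single degree which make one Pfister form unramified without making it
zero.

\begin{setup}
\label{notA}
\quad
Let $A$ be an $\bF_2$-vector space of dimension $4d^2-3d+1$, and let $r$ be as
in prop.~\ref{key}. Choose an integer $p$ such that
\[
  p\geqslant\dim{\textstyle\bigwedge^d}A,
  \qquad
  n:=pd\geqslant\dim A+3dr+d .
\]

There is a $p$-linear form $b$ on $\bigwedge^dA$ with $b(x,\dots,x)=1$ for all
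$x\neq0$. To see this, choose coordinates $x_i$. The function
$1+\prod_i(1+x_i)$ equals $1$ away from the origin, and it is a sum of
monomials of degrees between $1$ and $p$. As $x_i^2=x_i$ on $\bF_2$, we can
repeat factors so that each monomial has exactly $p$ of them. We then let the
$j$-th factor depend on the $j$-th argument.

Let $M$ be an integer greater than $p-1$ times the number of $d$-planes in $A$.
Put
\[
  V:=A_1\times\dots\times A_M\times C,
\]
where the $A_j$ are copies of $A$ and $\dim C=n-\dim A$. The space
$\bigwedge^nV$ is the direct sum of tensor products of exterior powers of the
factors. Define a linear form $\theta$ on it as follows:
\begin{itemize}
\item[(i)]
$\theta$ is non-zero on each line
$\bigwedge^{\dim A}A_j\otimes\bigwedge^{\dim C}C$;
\item[(ii)]
$\theta=b$ on each summand
$\bigwedge^dA_{j_1}\otimes\dots\otimes\bigwedge^dA_{j_p}$ with
$j_1<\dots<j_p$;
\item[(iii)]
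$\theta=0$ on all other summands.
\end{itemize}
We regard $\theta$ as a form on $J^n$ which vanishes on $J^{n+1}$, and set
\[
  \fa:=\{x\in J^n\mid\theta(x)=0\},\qquad u:=[A_1][C].
\]
Then $\fa$ is an ideal of $R$, because it contains $J^{n+1}$. Every $x\in J^n$
with $\theta(x)=1$ is congruent to $u$ modulo $\fa$. Finally, $A_1\times C$ is
a direct product of $p$ $d$-planes, so $\psi(u)\in\cP_n(K)$ for every Pfister
homomorphism $\psi$ over $K$.
\end{setup}

\begin{proposition}
\label{unramified}
In the notation of~\ref{notA}, let $\psi$ be a Pfister homomorphism over
$K=\kappa(\!(t)\!)$ which vanishes on $\fa$. Then $\psi(u)$ is unramified.
\end{proposition}

\begin{proof}
Suppose first that for some $j$, the class $\psi([\ell])$ is ramified for every
$d$-plane $\ell\subseteq A_j$. By (i) and prop.~\ref{key} we have
$\psi(u)=\psi([A_j][C])=0$, which is unramified.

Otherwise each $A_j$ contains a $d$-plane $\ell_j$ with $\psi([\ell_j])$
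unramified. By the choice of $M$, there are indices $j_1<\dots<j_p$ for which
these planes are copies of the same $d$-plane of $A$. By (ii),
$\theta([\ell_{j_1}]\cdots[\ell_{j_p}])=1$. Therefore
\[
  |\psi(u)|=|\psi([\ell_{j_1}])|\cdots|\psi([\ell_{j_p}])|\in W(\kappa).
  \qedhere
\]
\end{proof}

Write $\bar I^n(K):=I^n(K)/I^{n+1}(K)$.

\begin{lemma}[Orlov-Vishik-Voevodsky]
\label{OVV}
For $\varphi\in I^n(K)$ there is a field extension $K'/K$ such that
$\varphi_{K'}=0$ in $W(K')$ and the kernel of $\bar I^n(K)\to\bar I^n(K')$ is
generated by the class of $\varphi$.
\end{lemma}

\begin{proof}
We use the following statements from \cite[Th.~2.1, 4.1 and~4.2]{OVV}. Passing
to the function field of a form of dimension $>2^n$ is injective on $\bar I^n$.
For the function field of an $n$-fold Pfister form $\pi$, the kernel on
$\bar I^n$ is generated by the class of $\pi$.

Pass to the function field of the anisotropic part of $\varphi$, and repeat
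until $\varphi$ is hyperbolic. By the theorem of Arason and Pfister, each form
used has dimension $>2^n$, except possibly the last. If the last has dimension
$2^n$, it is similar to a Pfister form whose class in $\bar I^n$ is that of
$\varphi$. The lemma follows.
\end{proof}

\begin{proposition}
\label{nonzero}
In the notation of~\ref{notA}, there are a field $F\supseteq k$ and a
homomorphism $V\to F^\times/F^{\times2}$ such that the induced ring
homomorphism $\psi_0:R\to W(F)$ satisfies $\psi_0(\fa)=0$ and
$\psi_0(u)\neq0$.
\end{proposition}

\begin{proof}
Send a basis of $V$ to independent variables $t_i$, and let $F_0$ be the field
they generate over $k$. The induced map $\bigwedge^nV\to\bar I^n(F_0)$ is
injective. Indeed, take the second residues at $t_{i_1},\dots,t_{i_n}$ in
succession and then the dimension modulo~$2$. This kills $I^{n+1}(F_0)$ and
extracts the coefficient of $\pf{t_{i_1},\dots,t_{i_n}}$.

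Apply lemma~\ref{OVV} successively to the images of the finitely many elements
of $\fa$. We obtain $F/F_0$ such that $\fa$ maps to zero in $W(F)$, and such
that the kernel of $\bar I^n(F_0)\to\bar I^n(F)$ is the image of $\fa$. Since
$\theta(u)=1$, the class of $u$ does not lie in this kernel.
\end{proof}

\section{Quotients by simply connected subgroups}

We can now state the principal result.

\begin{theorem}
\label{ThB}
Let $k$ be algebraically closed of characteristic~$0$. Let $S$ be a simply
connected semisimple group over $k$ having a simple factor isomorphic to
$G_2$, to $F_4$, to $\Spin_{10}$, or to $\Spin_N$ with $N\geqslant7$ and
$N\equiv0,\pm1\pmod 8$. Then there are an integer $m$, a product $G$ of spin
groups and a closed embedding of $H:=S^m$ in $G$ such that:
\begin{itemize}
\item[(a)]
$G/H$ is not retract rational, and in particular not stably rational;
\item[(b)]
$H^n_{\mathrm{nr}}(k(G/H)/k,\bZ/2)\neq0$ for some $n>0$.
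\end{itemize}
\end{theorem}

The proof is given in~\ref{ThBproof}. The list of groups enters only through
the next lemma.

Given a quadratic space $(E,q)$ over $k$, a homomorphism $S\to\SO(q)$ and an
$S$-torsor $T$ over $K$, let $q_T\in W(K)$ be the class of the twisted form. We
call $(E,q)$ a \emph{Pfister representation of degree $d$} if $\dim E$ is even
and, for every field $K\supseteq k$:
\begin{itemize}
\item[(P1)]
$q_T\in\cP_d(K)$ for every $S$-torsor $T$ over $K$;
\item[(P2)]
the class of every $d$-fold Pfister form over $K$ equals $q_T$ for some $T$.
\end{itemize}

\begin{lemma}
\label{reps}
Every group $S$ as in theorem~\ref{ThB} has a Pfister representation of some
degree $d\geqslant3$.
\end{lemma}

\begin{proof}
A Pfister representation of a direct factor of $S$ is one of $S$. So we may
assume that $S$ is one of the simple groups listed.

For $G_2$, take the octonion algebra with its norm. The twisted forms are
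exactly the $3$-fold Pfister forms.

For $\Spin_{10}$, take the vector representation and $d=3$. By a theorem of
Pfister (cf.~\cite[XII.2]{Lam}), a $10$-dimensional form in $I^3(K)$ is
isotropic. It is thus Witt equivalent to a form similar to a $3$-fold Pfister
form, which gives (P1). Torsors induced from
$G_2\subset\Spin_7\subset\Spin_{10}$ give (P2).

For $F_4$, take the orthogonal sum of $\qf1$ and the Albert algebra with its
trace form, and $d=3$. We use the following theorem of Serre
(cf.~\cite[Part~1, Th.~22.4]{GMS}), bearing in mind that $2$ is a square. If
$\varphi$ is the trace form of an Albert algebra over $K$, there are a $3$-fold
Pfister form $\pi_3$ and a $5$-fold Pfister form $\pi_5$, divisible by $\pi_3$,
such that $\varphi\perp\pi_3\cong\qf{1,1,1}\perp\pi_5$. Write
$\pi_5=\sigma\pi_3$ with $\dim\sigma=4$. Then $q_T=(1+\sigma)\pi_3$, and
$1+\sigma$ is a unit, which gives (P1). For the algebra of hermitian
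$3\times3$ matrices over an octonion algebra, $q_T$ is the class of the
octonion norm, which gives (P2).

Now let $N=8j-1$, $8j$ or $8j+1$. Take the spin representation if $N$ is odd,
and a half-spin representation if $N$ is even. It is orthogonal of dimension
$2^d$, where $d=4j-1$, $4j-1$ or $4j$ respectively. The twist by $T$ of its
endomorphism algebra, with the adjoint involution, is the even Clifford algebra
of an odd-dimensional form, with its canonical involution. This form is the
twisted vector representation if $N$ is odd, and a non-degenerate hyperplane in
it if $N$ is even. Diagonalizing the form expresses the algebra as a tensor
product of quaternion algebras stable under the involution. By Becher's theorem
\cite{Be}, an orthogonal involution on a split algebra which decomposes in this
way is adjoint to a Pfister form. So the twisted form is similar to a Pfister
form, which gives (P1).

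For (P2), let $\pi_1,\dots,\pi_j$ be $3$-fold Pfister forms and let
$a_1,\dots,a_j\in K^\times$. Let $E^\pm$ be the half-spin representations of
$\Spin_8$, and let $\mu_2$ be the kernel of $E^+$; it acts on $E^-$ by $\pm1$.
The pair $(\pi_i,a_i)$ defines a torsor under $G_2\times\mu_2\subset\Spin_8$
which twists $E^+$ into $\pi_i$ and $E^-$ into $\qf{a_i}\pi_i$. Induce the
product of these torsors along $\Spin_8^j\to\Spin_{8j}\to\Spin_{8j+1}$.

The spin representation of $\Spin_{8j+1}$ restricts to
$\bigotimes_i(E_i^+\oplus E_i^-)$. Its irreducible summands are self-dual and
pairwise non-isomorphic, so they are mutually orthogonal. The twisted form is
therefore
\[
  \pi_1\cdots\pi_j\pf{a_1,\dots,a_j},
\]
an arbitrary $4j$-fold Pfister form. The summands with an even number of minus
signs make up a half-spin representation of $\Spin_{8j}$, which restricts to
the spin representation of $\Spin_{8j-1}$. If $a_j=1$, our torsor comes from
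$\Spin_8^{j-1}\times G_2\to\Spin_{8j-1}$, and it twists this representation
into $\pi_1\cdots\pi_j\pf{a_1,\dots,a_{j-1}}$. This proves (P2) in the two
remaining cases.
\end{proof}

\begin{setup}
\label{construction}
\quad
We now construct $G$. Fix a Pfister representation $(E,q)$ of $S$, of degree
$d$, and let $V$, $n$, $\fa$, $u$ be as in~\ref{notA}. Let
\[
  H:=\prod_\ell S,
\]
with one factor for each $d$-plane $\ell\subseteq V$. Let $E_\ell$ be the space
$E$ on which $H$ acts through the factor indexed by $\ell$.

Consider the polynomial ring $\bF_2[\xi_\ell]$ and its homomorphism
$\xi_\ell\mapsto[\ell]$ to $R$. The polynomials without constant term map onto
$J^d$. Let $\fb$ be the preimage of $\fa$, and choose generators
$g_1,\dots,g_e$ of this ideal. Each $g_i$ is a sum of distinct non-constant
monomials.

In $g_i$, replace $\xi_\ell$ by $E_\ell$, products by tensor products and sums
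by orthogonal sums. Then add the hyperbolic space on a faithful representation
of $H$. The result is a faithful orthogonal representation $(E_i,q_i)$ of $H$,
of even dimension. For an $H$-torsor $T=(T_\ell)$ over $K$ we have
\begin{equation}
\label{twist}
  (q_i)_T=g_i\bigl((q_{T_\ell})_\ell\bigr)\qquad\text{in }W(K).
\end{equation}
As $H$ is simply connected, these representations lift to a closed embedding
\[
  H\hookrightarrow G:=\Spin(q_1)\times\dots\times\Spin(q_e).
\]
Put $X:=G/H$. For $x\in X(K)$, let $T_x$ be the fiber of $G\to X$ over $x$. It
is an $H$-torsor over $K$.
\end{setup}

\begin{lemma}
\label{points}
In the notation of~\ref{construction}, an $H$-torsor $T=(T_\ell)$ over $K$ is
isomorphic to $T_x$ for some $x\in X(K)$ if and only if there is a Pfister
homomorphism $\psi$ over $K$, vanishing on $\fa$, with
$\psi([\ell])=q_{T_\ell}$ for all $\ell$.
\end{lemma}

\begin{proof}
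The torsors $T_x$ are exactly those which induce the trivial $G$-torsor
(cf.~\cite[I.5.4]{Se}). The form $q_i$ is hyperbolic, so its spinor norm is
surjective over $K$. Hence a $\Spin(q_i)$-torsor is trivial if and only if the
twisted quadratic form is hyperbolic. By \eqref{twist}, $T$ is therefore of the
form $T_x$ if and only if the homomorphism $\bF_2[\xi_\ell]\to W(K)$,
$\xi_\ell\mapsto q_{T_\ell}$, kills $\fb$. This means that its restriction to
the polynomials without constant term factors through $J^d/\fa$. The resulting
map on $J^d$ is a Pfister homomorphism by (P1).
\end{proof}

\begin{setup}
\label{ThBproof}
\begin{proof}[Proof of theorem~\ref{ThB}]
Take $H\subseteq G$ as in~\ref{construction}. For $x\in X(K)$, let $\psi_x$ be
the Pfister homomorphism attached to $T_x$ by lemma~\ref{points}, and put
\[
  \pi(x):=|\psi_x(u)|\in W(K).
\]
This is the class of an $n$-fold Pfister form. It depends only on the
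isomorphism class of $T_x$, and it is compatible with field extensions. It has
three further properties.
\begin{itemize}
\item[(1)]
\emph{The second residue of $\pi(x)$ vanishes at every discrete valuation of
$K$ which is trivial on $k$.}
The completion has the form $\kappa(\!(t)\!)$ with $k\subseteq\kappa$, so this
is prop.~\ref{unramified}.
\item[(2)]
\emph{We have $\pi(x_0)=0$ for $x_0\in X(k)$.}
Indeed $I(k)=0$.
\item[(3)]
\emph{There are a field $F\supseteq k$ and $x_1\in X(F)$ with
$\pi(x_1)\neq0$.}
Take $F$ and $\psi_0$ from prop.~\ref{nonzero}. By (P2) there are $S$-torsors
$T_\ell$ over $F$ with $q_{T_\ell}=\psi_0([\ell])$. By lemma~\ref{points},
$(T_\ell)\cong T_{x_1}$ for some $x_1$, and $\psi_{x_1}(u)=\psi_0(u)\neq0$.
\end{itemize}

Suppose that $X$ is retract rational. Let $X^\circ\to\Omega\to X^\circ$ be a
factorization of the identity, with $X^\circ$ dense open in $X$ and $\Omega$
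open in an affine space. The set $G(k)$ is dense in $G_F$, and translation does
not change the isomorphism class of $T_{x_1}$. So we may assume that
$x_1\in X^\circ(F)$. Choose $x_0\in X^\circ(k)$. The line through the images of
$x_0$ and $x_1$ in $\Omega$ gives a rational map $\bA^1_F\dashrightarrow X$,
that is, a point $x\in X(F(s))$. It is regular at $s=0$ and $s=1$, with values
$x_0$ and $x_1$.

By (1) and Milnor's exact sequence (cf.~\cite[IX.3]{Lam}), $\pi(x)$ comes from a
class $\pi_F\in W(F)$. For $i=0,1$, Hensel's lemma shows that $T_x$ and
$T_{x_i}$ become isomorphic over $F(\!(s-i)\!)$. As $W(F)$ injects into the
Witt ring of this field, we get $\pi(x_0)=\pi_F=\pi(x_1)$ in $W(F)$. This
contradicts (2) and (3), and proves (a).

For (b), let $\eta\in X(k(X))$ be the generic point. The completed local ring of
$X_F$ at $x_1$ is a power series ring over $F$. It embeds in an iterated Laurent
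series field $F'$ over $F$, and $T_\eta$ becomes isomorphic to $T_{x_1}$ over
$F'$. Since $W(F)$ injects into $W(F')$, the Pfister form $\pi(\eta)$ is
anisotropic. Its symbol in $H^n(k(X),\bZ/2)$ is then non-zero, by the Milnor
conjectures (cf.~\cite{Vo,OVV}). By (1), this symbol is unramified.
\end{proof}
\end{setup}

\section{Concluding remarks}

In small rank, theorems~\ref{ThA} and~\ref{ThB} are complementary. We still
assume that $k$ has characteristic~$0$.

\begin{corollary}
\label{dichotomy}
Let $S$ be a simply connected semisimple group whose simple factors all have
rank $\leqslant4$. The following are equivalent:
\begin{itemize}
\item[(a)]
$S$ is special;
\item[(b)]
$G/S^m$ is rational for every $m$ and every closed embedding of $S^m$ in a
connected linear algebraic group $G$;
\item[(c)]
all these varieties $G/S^m$ are retract rational.
\end{itemize}
\end{corollary}

\begin{proof}
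Theorem~\ref{ThA} gives (a)$\Rightarrow$(b), and (b)$\Rightarrow$(c) is clear.
If $S$ is not special, it has a factor $G_2$, $\Spin_7$, $\Spin_8$, $\Spin_9$ or
$F_4$, and (c) fails by theorem~\ref{ThB}.
\end{proof}

\begin{remark}
The choice of the ambient group in theorem~\ref{ThB} is essential. Generically
free linear quotients by $G_2$ are stably rational (cf.~\cite[\S4]{CTS}), so
$\SL_N/G_2^m$ is stably rational for every embedding $G_2^m\subseteq\SL_N$. Thus
problem~\ref{RatPbm} can have a negative answer for a group $H$ for which the
stable form of Noether's problem has an affirmative one. Our results say nothing
about Noether's problem for $\PGL_n$, $\Spin_n$ or $E_8$.
\end{remark}

The exponent $m$ given by our construction is very large, and we have made no
attempt to lower it. The proof needs many factors in both $G$ and $H$, and it
needs a Pfister representation. It therefore leaves the following open.

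\begin{question}
Is there an irrational homogeneous variety $G/H$ with $H$ almost simple? Is
there one with $H$ a power of $E_6$, $E_7$, $E_8$, or of a group $\Spin_N$ with
$N\geqslant11$ which is not covered by theorem~\ref{ThB}?
\end{question}

\end{document}
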